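\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\pa}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\dr}{\mathrm{dr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\lra}[1]{\langle #1\rangle}

\begin{document}

\title[Green--Kubo diffusion in the $q$-boson chain]{Derivation of the exact Green--Kubo diffusion coefficients of the quantum $q$-boson chain}
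\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equilibrium current correlations of the $q$-boson chain, an integrable lattice version of the 1D delta Bose gas. For every $0\le q<1$, every nonzero temperature and every density, we prove that the Green--Kubo integral of each local conserved charge has a Ces\`aro limit once the Drude weight is subtracted. The limit is given by the formula predicted by De Nardis, Bernard and Doyon. In particular, the Green--Kubo coefficient of the energy is finite and strictly positive. We find an exact operator identity in which the currents enter only linearly or through antisymmetric products with the densities. A cancellation structure then reduces the long-time problem to equal-time estimates.
\end{abstract}
\keywords{Quantum Many-body Dynamics, Green--Kubo Formula, Diffusion, $q$-Boson Chain, Generalized Hydrodynamics}
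\maketitle
\tableofcontents

\section{Introduction}
In the Heisenberg picture, an observable $A$ of the quantum $q$-boson chain evolves by
\begin{equation}\label{equ:dynamics}
\pa_tA=\delta A:=i[H,A],\qquad H=\sum_{x\in\Z}H_x,\qquad H_x=-\tfrac12\big(b_{x+1}^*b_x+b_x^*b_{x+1}\big).
\end{equation}
Each site carries a copy of $\ell^2(\mathbb N_0)$ with number operator $n_x$, and
\[
b|n\rangle=[n]^{1/2}|n-1\rangle,\qquad [n]=\frac{1-q^n}{1-q},\qquad 0\le q<1 .
\]
The terms $H_x$ are bounded. The interaction comes from the nonlinear dependence of the hopping amplitude on the occupation. A continuum limit with $q\to1$ gives the repulsive Lieb--Liniger gas, see \cite{BIK98,vD06}.

The $N$-particle scattering states are labelled by rapidities $\theta_1,\dots,\theta_N\in\T=\R/2\pi\Z$, and every $Q[h]=\sum_ih(\theta_i)$ is conserved. The Hamiltonian is $Q[E]$ with $E(\theta)=-\cos\theta$. If $h$ is a trigonometric polynomial, then $Q[h]$ has a local density $\rho[h]$ and a local current $j[h]$, constructed in Section \ref{sec:reduction}, with
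\[
\delta\rho[h](x)=j[h](x-1)-j[h](x).
\]
Here $A(x)$ is the translate of $A$ by $x$. For $\beta\in\R$ and $\mu>0$, let $\om$ be the limit as $\Lambda\uparrow\Z$ of the Gibbs states $\om_\Lambda$ with density matrices proportional to $e^{-\beta H_\Lambda-\mu N_\Lambda}$ on intervals $\Lambda$. Linear transport is encoded in the total current correlation
\[
\Gamma_h(t)=\sum_{x\in\Z}\om\big(j[h]^*\,;\,e^{t\delta}j[h](x)\big),\qquad \om(A;B)=\om(AB)-\om(A)\om(B).
\]
The time average of $\Gamma_h$ is the Drude weight. The time integral of the remainder is the Green--Kubo coefficient. To show that such a coefficient is finite and nonzero for an interacting Hamiltonian system is a basic problem of nonequilibrium statistical mechanics \cite{BLR00}.

For integrable systems, generalized hydrodynamics \cite{BCDF16,CDY16} predicts the Drude weight \cite{DS17}, and De Nardis, Bernard and Doyon \cite{DBD18,DBD19} predicted the Green--Kubo coefficient, see also \cite{GHKV18}. Both predictions are expressed through the scattering shift
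\[
\vp(\theta)=\sum_{k\in\Z}q^{|k|}e^{ik\theta}=\frac{1-q^2}{1-2q\cos\theta+q^2},\qquad Th(\theta)=\frac1{2\pi}\int_\T\vp(\theta-\theta')h(\theta')d\theta',
\]
and the solution $\ve$ of the Yang--Yang equation \cite{YY69}
\begin{equation}\label{equ:YY}
\ve=\mu+\beta E-T\log(1+e^{-\ve}).
\end{equation}
We put
\begin{equation}\label{equ:TBA}
\vt=\frac1{1+e^{\ve}},\quad h^\dr=(1-T\vt)^{-1}h,\quad v=\frac{(E')^\dr}{1^\dr},\quad \chi=\frac{\vt(1-\vt)1^\dr}{2\pi},
\end{equation}
and $\vp^\dr(\cdot,\theta')=\big(\vp(\cdot-\theta')\big)^\dr$. Our goal is to prove both predictions from the dynamics \eqref{equ:dynamics}.

\begin{theorem}[Main theorem]\label{thm:main}
Let $0\le q<1$, $\beta\in\R$ and $\mu>0$. Then the state $\om$ exists and \eqref{equ:YY} has a unique continuous solution. For every real trigonometric polynomial $h$, we have as $t\to\infty$
\begin{equation}\label{equ:main}
\int_0^t\!\!\int_0^t\Gamma_h(s-s')\,ds\,ds'=\mathsf D[h]\,t^2+\mathsf L[h]\,t+o(t),
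\end{equation}
where, with $f=h^\dr/1^\dr$,
\begin{align}
\mathsf D[h]&=\int_\T\chi\,(v\,h^\dr)^2\,d\theta,\label{equ:drude}\\
\mathsf L[h]&=\frac12\iint_{\T^2}\chi(\theta)\chi(\theta')\,|v(\theta)-v(\theta')|\,\vp^\dr(\theta,\theta')^2\big(f(\theta)-f(\theta')\big)^2d\theta\,d\theta'.\label{equ:onsager}
\end{align}
Moreover, $0<\mathsf L[h]<\infty$ unless $h$ is constant.
\end{theorem}

\begin{remark}[Green--Kubo and Einstein forms]
Equivalently, $\mathsf L[h]$ is the limit of $\int_{-t}^t(1-|s|/t)(\Gamma_h(s)-\mathsf D[h])ds$. If $C(x,t)=\om(\rho[h]^*;e^{t\delta}\rho[h](x))$, the continuity equation shows that the left side of \eqref{equ:main} equals $\frac12\sum_xx^2\big(C(x,t)+C(x,-t)-2C(x,0)\big)$. Adding a local gradient to $\rho[h]$ adds a time derivative to $j[h]$, which affects neither coefficient.
\end{remark}

\begin{remark}[Energy transport at infinite temperature]
For $\beta=0$ we have $\vt=\nu:=e^{-\mu}$, and \eqref{equ:onsager} becomes
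\[
\mathsf L[E]=\frac{4\nu^2}{3\pi^2}\Big(\frac{1-\nu}{1-\nu q}\Big)^3\int_0^{2\pi}\sin^3\frac u2\,\Big(\sum_{k\in\Z}\frac{q^{|k|}e^{iku}}{1-\nu q^{|k|}}\Big)^2du .
\]
At $q=0$ this equals $32\nu^2(1-\nu)/(9\pi^2)$.
\end{remark}

\begin{remark}[Scope]
We do not prove pointwise decay of $\Gamma_h(t)-\mathsf D[h]$, nor a Navier--Stokes equation out of equilibrium. The Lieb--Liniger gas and the XXZ chain are not covered.
\end{remark}

The rigorous results on the Green--Kubo coefficients of Bethe ansatz chains have so far been lower bounds. Prosen \cite{Pro14} obtained such bounds from quadratically extensive charges, and Doyon \cite{Doy22} developed a general projection method, see also \cite{MKP17}. In \cite{Doy22,MDY20} it was observed that the projection onto products of two charges, evaluated with the formulas of generalized hydrodynamics, reproduces the prediction of \cite{DBD18}. The missing statement is that nothing else contributes. Exact coefficients are known for classical hard rods \cite{LPS68,Spo82} and for some cellular automata \cite{MKlP17}. For the classical Toda lattice, Aggarwal and Nicoletti recently treated the fluctuations \cite{AN26a} and the hydrodynamic limit \cite{AN26b}. For quantum models, the mean currents are understood \cite{BPP20,YS20}, and \cite{DH23} describes the obstacles to a microscopic treatment of the dynamics. To our knowledge, Theorem \ref{thm:main} is the first proof of the formula of \cite{DBD18}, and even of a finite upper bound, for a quantum system with a rapidity-dependent scattering shift.

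There are three main difficulties.
\begin{enumerate}
\item The upper bound. A lower bound needs only some slow observables. An upper bound has to exclude all others, including unknown conserved charges.
\item The size of the effect. Diffusion is a correction of relative order $1/t$ in \eqref{equ:main}. It is carried by four-point functions at distances of order $t$, where no clustering estimate applies.
\item The equilibrium state. The local Hilbert spaces have infinite dimension and the scattering shift involves charges of all ranges. We therefore need weighted estimates that are polynomial in the range.
\end{enumerate}

Our starting point is the treatment of the nonlinear terms by Chen, Shen, Zhang and Zhang \cite[Section 6]{CSZZ24} in their derivation of the 1D Vlasov--Poisson equation, which builds on \cite{ZZM02}. They pair the primitive of one conserved moment with the flux of another and use both continuity equations to exchange the two roles, at the cost of total derivatives. This controls products of quantities that converge only weakly, in the spirit of the div--curl lemma \cite{Tar79}. We apply the same cancellation to quantum fields in equilibrium and cut the primitive off at a length $R$. The two resulting errors balance when $R$ is of order $t$, and this balance gives the diffusive scale.

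\subsection{Outline of the Proof of the Main Theorem}
The proof has five steps.

\medskip\noindent\textbf{Step 1. Preliminary reduction to an operator identity.}
In Section \ref{sec:reduction} we write the position operator conjugate to the rapidities as a first moment plus bilocal sums of charge densities. Its time derivative gives an identity for the currents whose nonlinear terms all have the form $j_a\rho_b-\rho_aj_b$. This position operator is the lattice analogue of the one used in \cite{DH23}. Bilocal charges also appear in \cite{BBL09}.

\medskip\noindent\textbf{Step 2. Weighted uniform estimates.}
In Section \ref{sec:estimates} we prove clustering at all temperatures. We deduce a bound and a Wick formula for long bilinear sums of local observables.

\medskip\noindent\textbf{Step 3. The cancellation structure.}
In Section \ref{sec:cancellation} we show that, for every $R$, the centered nonlinear term is the time derivative of an observable of size $R^{1/2}$, up to an error of size $R^{-1/2}$. Hence it contributes $O(t)$ to \eqref{equ:main}.

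\medskip\noindent\textbf{Step 4. Identification of the static quantities.}
In Section \ref{sec:static} we derive \eqref{equ:YY} and the covariance of the charges from the same identity. The Bethe equations are not used.

\medskip\noindent\textbf{Step 5. Convergence of the quadratic term.}
In Section \ref{sec:convergence} we prove that bilinear sums of range $t$ are transported linearly over times of order $t$. This identifies the limit.

\medskip
The known facts that we use are stated in Appendices \ref{app:HL} and \ref{app:Araki}.

\section{Preliminary Reduction: An Exact Identity for the Currents}\label{sec:reduction}
In this section we work with finitely many particles on $\Z$. We first fix a class of observables.

Let $N_k=\sum_{|x|\le k}n_x$. Consider series $A=\sum_{k\ge1}A_k$, where $A_k$ acts on the sites $|x|\le k$ and commutes with $N_k$, and put
\[
|A|_{p,r}=\sum_kk^r\,\|A_k(1+N_k)^{-p}\|.
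\]
We write $A\in\fS$ if, for some $p$, this is finite for all $r$. The class $\fS$ is closed under products, adjoints and translations. We call $A$ \emph{local} if the series is finite. We say that $A$ \emph{kills the vacuum} if each $A_k$ annihilates the empty configuration. In that case $\sum_xA(x)$ converges on every finite configuration.

Let $z=e^{-i\theta}$, write $h=\sum_mh_mz^m$, and put $Q_m=Q[z^m]$. We use the Hall--Littlewood polynomials $\psi_\bx$, $\bx\in\Z^N$, and their properties (P1)--(P3) from Appendix \ref{app:HL}. Those with \emph{sorted} index $x_1\ge\dots\ge x_N$ form an orthogonal basis of the $N$-particle space $\mathcal F_N$. For sorted $\bx$ and $i<j$, define
\[
t_i^a\psi_\bx=\psi_{\bx+ae_i},\qquad t_{ij}^{ab}\psi_\bx=\psi_{\bx+ae_i+be_j},\qquad \rho_m(y)=\sum_it_i^m1_{\{x_i=y\}} .
\]

\begin{lemma}\label{lem:local}
On $\mathcal F_N$ we have $\|t_i^a\|\le CN$. If $a\ge b$, then $\|t_{ij}^{ab}\|\le CN^2$. Here $C$ depends only on $q$. The operator $\rho_m=\rho_m(0)$ is local, kills the vacuum, and satisfies $\sum_y\rho_m(y)=Q_m$.

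For a real trigonometric polynomial $g$, put $\delta_g=i[Q[g],\cdot\,]$. There are local operators $j_m^g$ that kill the vacuum and satisfy
\begin{equation}\label{equ:continuity}
\delta_g\rho_m(y)=j_m^g(y-1)-j_m^g(y).
\end{equation}
For each $r$, the norms $|\rho_m|_{4,r}$ and $|j_m^g|_{4,r}$ grow at most polynomially in $m$.
\end{lemma}
\begin{proof}
Let $a\ge0$. By (P1)--(P3), the sum $t_1^a+\dots+t_l^a$ applies $Q_a$ to the first $l$ particles, and the result stays to the right of $x_l$. It is therefore the restriction of $Q_a\otimes1$, acting on $\mathcal F_l\otimes\mathcal F_{N-l}$, to the span of the jointly sorted basis vectors. The squared norms of such a vector in $\mathcal F_N$ and in $\mathcal F_l\otimes\mathcal F_{N-l}$ differ by one $q$-binomial coefficient, which lies between $1$ and $\prod_{k\ge1}(1-q^k)^{-1}$. Since $\|Q_a\|\le l$ on $\mathcal F_l$, the sum has norm at most $Cl$. Taking differences bounds $t_i^a$. For $a\le0$ we use the last particles instead.

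If $a\ge0$, expanding the first $i$ coordinates by (P2) and (P3) gives $t_{ij}^{ab}=t_j^bt_i^a$. If $b\le0$, we get $t_{ij}^{ab}=t_i^at_j^b$ in the same way. One of these cases occurs whenever $a\ge b$.

By (P2) and (P3), $\rho_m$ involves only the particles in $I=[-|m|,|m|]$ and leaves them in $I$. So it acts on the sites of $I$, and the first bound, applied to these particles, bounds it by $CN_I^2$. Its sum is $Q_m$ by (P1).

Since $[Q[g],Q_m]=0$, we can define\[
j_m^g=\sum_{y>0}\delta_g\rho_m(y)=-\sum_{y\le0}\delta_g\rho_m(y).
\]
Each term is supported within distance $\ell=|m|+C_g$ of $y$. The first expression acts trivially to the left of $-\ell$, and the second to the right of $\ell$. Hence $j_m^g$ is supported in $[-\ell,\ell]$. On configurations inside this interval only the terms with $y\le2\ell$ contribute, which gives the bound $C\ell^2N_\ell^4$.
\end{proof}

Thus $\rho[h]=\sum h_m\rho_m$ and $j^g[h]=\sum h_mj_m^g$ belong to $\fS$ for all $h\in C^\infty(\T)$, and $\delta_g$ is a derivation of $\fS$. We have $\rho[1]=n_0$, $\delta=\delta_E$ and $j[h]=j^E[h]$.

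\begin{lemma}[Current identity]\label{lem:identity}
For $f\in C^\infty(\T)$ there is $K_f\in\fS$ such that
\begin{equation}\label{equ:identity}
O=j^g[f]+\sum_{m,k}f_mq^{|k|}\Big(j^g_{m+k}(0)\rho_{-k}(0)-\rho_{m+k}(1)j^g_{-k}(0)\Big)+\delta_gK_f-\rho[fg']
\end{equation}
kills the vacuum, and $\sum_xO(x)=0$ on every finite configuration.
\end{lemma}
\begin{proof}
With $\Delta$ as in Appendix \ref{app:HL}, the function $\Delta\psi_\bx$ is the antisymmetrization of $z^\bx\Omega$, where $\Omega=\prod_{i<j}(z_i-qz_j)/|z_i-qz_j|$. Let $D_i=z_i\pa_{z_i}=i\pa_{\theta_i}$. Each factor of $\Omega$ equals $z_i(1-qz_j/z_i)^{1/2}(1-qz_i/z_j)^{-1/2}$, so
\[
\Omega^{-1}D_i\Omega=\frac{N-1}2+\frac12\sum_{j\ne i}\sgn(j-i)\,\vp(\theta_i-\theta_j).
\]
Define $Y_m=\Delta^{-1}\sum_iz_i^m\big(D_i-\frac{N-1}2\big)\Delta$. The sum commutes with antisymmetrization. With $B_{ab}=\sum_{i<j}t_{ij}^{ab}$, we obtain on finite configurations
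\begin{equation}\label{equ:Y}
Y_m=\sum_yy\,\rho_m(y)+\frac12\sum_kq^{|k|}\big(B_{m+k,-k}-B_{-k,m+k}\big),\qquad \delta_gY_m=Q[z^mg'].
\end{equation}

From now on we use the convention $\sgn0=-1$. We claim that
\begin{equation}\label{equ:bilocal}
\frac12(B_{ab}-B_{ba})=\frac12\sum_{y,y'}\sgn(y-y')\rho_a(y)\rho_b(y')+\sum_yK_{ab}(y),
\end{equation}
where $K_{ab}$ is local, kills the vacuum, and $|K_{ab}|_{4,r}$ is polynomially bounded in $a,b$. Exchanging $a$ and $b$ reverses the sign of the double sum, up to terms with $|y-y'|\le|a|+|b|$. So we may assume $a\ge b$. By (P1), $B_{ab}+B_{ba}=Q_aQ_b-Q_{a+b}$. Hence the left side of \eqref{equ:bilocal} is $B_{ab}-\frac12Q_aQ_b+\frac12Q_{a+b}$. In $B_{ab}$, group the pairs according to $x_i=y$ and $x_j=y'$. If $y-y'>|a|+|b|$, the group equals $\rho_a(y)\rho_b(y')$ by (P2) and (P3). Each remaining group acts on the interval $I$ of radius $2(|a|+|b|)$ around $y$, and is bounded by $CN_I^4$ by Lemma \ref{lem:local}. This proves the claim.

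Finally, we apply $\delta_g$ to \eqref{equ:Y} and sum by parts using \eqref{equ:continuity}. The first moment gives $\sum_yj^g_m(y)$. The double sum in \eqref{equ:bilocal} gives $\sum_y\big(j^g_a(y)\rho_b(y)-\rho_a(y+1)j^g_b(y)\big)$. Multiply by $f_m$ and sum over $m$, with $K_f=\sum f_mq^{|k|}K_{m+k,-k}$. All series converge by the polynomial bounds.
\end{proof}

\section{Weighted Uniform Estimates in the Gibbs State}\label{sec:estimates}
In this section we construct $\om$ and transfer Lemma \ref{lem:identity} to it. Clustering in one dimension is due to Araki \cite{Ara69} for finite-dimensional sites. We include a proof for our sites, cutting the chain into blocks as in \cite{KK25}. Semicolons denote cumulants, with the order of the factors preserved.

\begin{lemma}[Weighted clustering]\label{lem:cluster}
The states $\om_\Lambda$ converge to a translation invariant state $\om$ with $\om(N_k^p)\le C_pk^p$. For $2\le n\le4$ and all $p,r$ there is $r'$ such that
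\begin{equation}\label{equ:cluster}
\big|\om\big(A^1(x_1);\dots;A^n(x_n)\big)\big|\le C\big(1+\max_{i,j}|x_i-x_j|\big)^{-r}\prod_i|A^i|_{p,r'} .
\end{equation}
For $A\in\fS$, the function $\om(A)$ is $C^1$ in $(\beta,\mu)$, with
\begin{equation}\label{equ:derivatives}
\pa_\beta\om(A)=-\sum_x\om(H_x;A),\qquad \pa_\mu\om(A)=-\sum_x\om(n_x;A).
\end{equation}
\end{lemma}
\begin{proof}
All constants below are uniform in $\Lambda$ and locally uniform in $(\beta,\mu)$.

\textbf{Step 1. Deleting bonds.} Delete $n$ bonds from $H_\Lambda$, one at a time. Let $H'$ be the resulting Hamiltonian and $\sigma$ its Gibbs state, which is a product over blocks. Then $e^{-\beta H_\Lambda/2}=Ve^{-\beta H'/2}$, where $V=V_1\cdots V_n$ and each $V_k$ is as in (A2) of Appendix \ref{app:Araki}. Since $N_\Lambda$ commutes with all $H_x$,
\[
\om_\Lambda(X)=\sigma(V^*XV)/\sigma(V^*V).
\]
First delete the bonds adjacent to a site $x$, and take $1<y<e^{\mu/2}$. The operator $y^{n_x}Vy^{-n_x}$ is bounded, by (A2) for the conjugated interaction. Hence $\om_\Lambda(y^{2n_x})\le C\sigma(y^{2n_x})\le C$, and the moment bound follows.

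Next suppose that $2\le n\le\ell$, that the deleted bonds are at least $4\ell$ apart, and that $X$ is bounded and supported farther than $2\ell$ from them. Replacing each $V_k$ by $V_k^\ell$ gives
\begin{equation}\label{equ:cut}
\Big|\om_\Lambda(X)-\frac{\sigma(XP_1\cdots P_n)}{\sigma(P_1\cdots P_n)}\Big|\le\frac{C^\ell}{\ell!}\|X\|,\qquad P_k=(V_k^\ell)^*V_k^\ell .
\end{equation}
The $P_k$ have disjoint supports, and $G^{-2}\le P_k\le G^2$.

\textbf{Step 2. Decay.} Let $0\le A,B\le1$, with $B$ supported at distance $d$ to the right of $A$. Delete $\ell\sim\sqrt d$ bonds between them, so that $\sigma=\sigma_0\otimes\dots\otimes\sigma_\ell$. Starting from $X_0=A$ and $Y_0=1$, define operators on the successive blocks by the partial expectations $X_{k+1}=\sigma_k(X_kP_{k+1})$ and $Y_{k+1}=\sigma_k(Y_kP_{k+1})$. If $X\ge0$ acts on block $k$ away from $P_{k+1}$, then
\[
G^{-2}\sigma_k(X)\le\sigma_k(XP_{k+1})\le G^2\sigma_k(X).
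\]
Suppose that $aY_k\le X_k\le bY_k$, and put $c=\sigma_k(X_k)/\sigma_k(Y_k)$. Then
\[
X_{k+1}-aY_{k+1}\ge G^{-4}(c-a)Y_{k+1},\qquad bY_{k+1}-X_{k+1}\ge G^{-4}(b-c)Y_{k+1}.
\]
So $b-a$ shrinks by the factor $1-G^{-4}$ at each step. Testing the final inequality against $B$ and against $1$, and using \eqref{equ:cut}, we get
\begin{equation}\label{equ:decay}
|\om_\Lambda(A;B)|\le Ce^{-\sqrt d/C}\|A\|\|B\| .
\end{equation}
By linearity, this holds for all bounded $A,B$ with such supports.

\textbf{Step 3. The limit.} For $\Lambda\subset\Lambda'$, delete the bonds at the two ends of $\Lambda$. By \eqref{equ:cut} and \eqref{equ:decay}, $\om_{\Lambda'}(A)-\om_\Lambda(A)\to0$ as $\Lambda\uparrow\Z$, for every bounded local $A$. The limit does not depend on the sequence of intervals, so it is translation invariant. The moment bound extends the convergence to all local $A$.

Now take at most four local factors of range at most $k$, split into two groups by a gap $d$. Truncate each group to at most $d$ particles in its support. By the moment bound and \eqref{equ:decay}, the expectation factorizes up to an error $Ck^{r'}d^{-r}$ times the weighted norms. A cumulant vanishes under exact factorization. Choosing the largest gap and summing over the series gives \eqref{equ:cluster}. Formulas \eqref{equ:derivatives} hold in finite volume, and they pass to the limit by the uniformity of these bounds.
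\end{proof}

Let $\cH$ be the Hilbert space obtained from $\fS$ with the nonnegative form
\[
\lra{A,B}=\sum_x\om(A^*;B(x)).
\]
From now on, $\|\cdot\|$ is the norm of $\cH$. In $\cH$, constants vanish and $A(x)=A$. In particular $\delta_g\rho[h]=0$ and $H_0=\rho[E]$ in $\cH$. We write $\widetilde A=A-\om(A)$.

By (A1), for local $A$ the series $e^{t\delta}A$ converges in $\fS$ for all $t\in\mathbb C$, and it is the limit of the finite-volume evolutions. Therefore $\om\circ\delta=0$, and the KMS relation $\om(BA)=\om(A\,e^{i\beta\delta}B)$ holds for local $A,B$. The operator $\delta$ is skew-symmetric on $\cH$ and has a dense set of entire vectors. Its closure generates a unitary group $U_t$, and $\Gamma_h(t)=\lra{j[h],U_tj[h]}$.

\begin{lemma}\label{lem:state}
The following hold.
\begin{enumerate}
\item[(i)] We have $\om\circ\delta_g=0$. Hence $\delta_g$ is skew-symmetric on $\cH$, and
\begin{equation}\label{equ:symmetry}
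\lra{j^g[h_1],\rho[h_2]}=\lra{\rho[h_1],j^g[h_2]}.
\end{equation}
\item[(ii)] If $O\in\fS$ kills the vacuum and $\sum_xO(x)=0$ on finite configurations, then $\om(O)=0$ and $\|O\|=0$.
\item[(iii)] The functional $\bar\rho(h)=\om(\rho[h])$ is a finite positive measure on $\T$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), let $B=\rho[g]$. Then $e^{i\beta\delta}B=B$ in $\cH$, so the KMS relation gives $\sum_x\om(B(x);A)=\sum_x\om(A;B(x))$. This says $\om(\delta_gA)=0$. Apply it to $A=\rho[h_1]^*\rho[h_2](x)$, multiply by $x$ and sum by parts to get \eqref{equ:symmetry}.

For (ii), let $\om^L$ agree with $\om$ on $[1,L]$ and be the vacuum elsewhere. Terms $O_k(x)$ supported outside $[1,L]$ vanish in this state. For each $k$, at most $4k$ terms meet both $[1,L]$ and its complement, and by the moment bound their total is $O(1)$ in mean square. Therefore $X_L=\sum_{x=1}^LO(x)$ satisfies $\om(X_L^*X_L)=O(1)$, which proves (ii).

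The same decomposition gives $L\bar\rho(h)=\om^L(Q[h])+O(1)$. Since $Q[h]\ge0$ for $h\ge0$, we get (iii).
\end{proof}

For a compactly supported, piecewise continuous function $w$, $R\ge1$, and centered $A,B\in\fS$, put
\[
\Xi_R[w,A,B]=R^{-1/2}\sum_{s\in\Z}w(s/R)\,A(s)B(0).
\]

\begin{lemma}[Bilinear estimates]\label{lem:wick}
For each $p$ there is $r$ such that, for centered $A,B$ and finitely supported $\sigma:\Z\to\mathbb C$,
\begin{equation}\label{equ:bilinear}
\Big\|\sum_s\sigma(s)A(s)B(0)\Big\|\le C\|\sigma\|_{\ell^2}|A|_{p,r}|B|_{p,r}.
\end{equation}
Moreover, as $R\to\infty$, the product $\lra{\Xi_R[w_1,A_1,B_1],\Xi_R[w_2,A_2,B_2]}$ tends to
\begin{equation}\label{equ:wick}
\lra{A_1,A_2}\lra{B_1,B_2}\int\overline{w_1(s)}w_2(s)ds+\lra{A_1,B_2}\lra{B_1,A_2}\int\overline{w_1(s)}w_2(-s)ds .
\end{equation}
\end{lemma}
\begin{proof}
Since the factors are centered, $\om\big((A_1(s)B_1)^*;A_2(x+s')B_2(x)\big)$ equals
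\[
\om\big(A_1^*(s)A_2(x+s')\big)\,\om\big(B_1^*B_2(x)\big)+\om\big(A_1^*(s)B_2(x)\big)\,\om\big(B_1^*A_2(x+s')\big)
\]
plus a fourth cumulant. By \eqref{equ:cluster}, the cumulant is absolutely summable over $(s,s',x)$. After summation over $x$, the two products are summable functions of $s'-s$ and of $s'+s$, respectively. Young's inequality gives \eqref{equ:bilinear}, and convergence of Riemann sums gives \eqref{equ:wick}.
\end{proof}

\section{Linearization of the Currents via a Cancellation Structure}\label{sec:cancellation}
In this section we control the nonlinear term of \eqref{equ:identity}. For a smooth kernel $\ka(\theta,\theta')=\sum\ka_{ab}z^az'^b$, define
\[
P_\ka(s)=\sum_{a,b}\ka_{ab}\,\widetilde\rho_a(s)\widetilde\rho_b(0),\qquad
\cN^g_\ka(s)=\sum_{a,b}\ka_{ab}\Big(\widetilde j^g_a(s)\widetilde\rho_b(0)-\widetilde\rho_a(s+1)\widetilde j^g_b(0)\Big).
\]
Here $s$ is the separation of the two factors, and we write $\cN_\ka^g=\cN_\ka^g(0)$. The pairing of a density with the truncated primitive of another one is
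\[
\Pi_R=\sum_sW(s/R)P_\ka(s),\qquad W(s)=\tfrac12\sgn(s)(1-|s|)_+ .
\]
The first identity below is the cancellation of \cite{CSZZ24,ZZM02} in our setting. Its consequence for expectations is Zamolodchikov's factorization argument \cite{Zam04}.

\begin{lemma}[Cancellation]\label{lem:cancel}
For finitely supported $\sigma$, we have in $\cH$
\begin{equation}\label{equ:cancel}
\delta_g\sum_s\sigma(s)P_\ka(s)=\sum_s\big(\sigma(s+1)-\sigma(s)\big)\cN^g_\ka(s).
\end{equation}
Moreover, $\om(\cN^g_\ka)=0$, and for all $R\ge1$
\begin{equation}\label{equ:quantitative}
\|\Pi_R\|\le C_\ka R^{1/2},\qquad \|\cN^g_\ka-\delta_g\Pi_R\|\le C_{\ka,g}R^{-1/2}.
\end{equation}
\end{lemma}
\begin{proof}
The two continuity equations give
\[
\delta_g\big(\widetilde\rho_a(s)\widetilde\rho_b(0)\big)=\big(\widetilde j^g_a(s-1)-\widetilde j^g_a(s)\big)\widetilde\rho_b(0)+\widetilde\rho_a(s)\big(\widetilde j^g_b(-1)-\widetilde j^g_b(0)\big).
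\]
Translate the term containing $\widetilde j^g_b(-1)$ by one site. This shows $\delta_gP_\ka(s)=\cN^g_\ka(s-1)-\cN^g_\ka(s)$, both in $\cH$ and in expectation. Summation by parts gives \eqref{equ:cancel}. Also, $\om(\cN^g_\ka(s))$ does not depend on $s$, and it tends to zero by \eqref{equ:cluster}.

For $\sigma(s)=W(s/R)$, we have $\sigma(s+1)-\sigma(s)=1_{\{s=0\}}+u(s)$ with $\|u\|_{\ell^2}\le CR^{-1/2}$. Now \eqref{equ:quantitative} follows from \eqref{equ:bilinear}, because $\ka_{ab}$ decays rapidly and the bounds of Lemma \ref{lem:local} are polynomial.
\end{proof}

Taking $R=t$ already gives $\|\int_0^tU_s\cN^E_\ka ds\|\le Ct^{1/2}$. To treat the linear terms, put
\[
S=1+\vp*\bar\rho,\qquad \sM f=Sf-\vp*(f\bar\rho),
\]
where $\vp*\bar\rho=\int\vp(\cdot-\theta')\bar\rho(d\theta')$. The equation $\sM f=h$ reads $f=S^{-1}(h+\vp*(f\bar\rho))$, and the right side is a contraction on $C(\T)$. Since $\vp$ is smooth, $\sM$ is an automorphism of $C^\infty(\T)$. It is symmetric with respect to $\bar\rho$, and $\sM1=1$. We set $v_g=\sM^{-1}g'$, and write $f\vp$ for the kernel $f(\theta)\vp(\theta-\theta')$.

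\begin{lemma}\label{lem:linear}
The mean current $\bar j^g(h)=\om(j^g[h])$ is the measure $v_g\bar\rho$. For smooth $f,f_1,f_2$, we have in $\cH$
\begin{align}
j^g[\sM f]&=\rho[\sM(v_gf)]-\cN^g_{f\vp}-\delta_gK_f,\label{equ:linear}\\
\lra{\rho[\sM f_1],\rho[\sM f_2]}&=\lra{n_0,\rho[\sM(\overline{f_1}f_2)]}.\label{equ:diagonal}
\end{align}
The last two terms of \eqref{equ:linear} are orthogonal to every $\rho[h]$.
\end{lemma}
\begin{proof}
We apply Lemma \ref{lem:state}(ii) to \eqref{equ:identity}, and write each factor as its mean plus its centered part. The centered quadratic part is $\cN^g_{f\vp}$. Taking expectations and using $\om(\cN^g_{f\vp})=0$ gives
\[
\bar j^g(\sM f)=\bar\rho(fg')=\bar\rho(v_g\,\sM f).
\]
Hence $\bar j^g=v_g\bar\rho$, and so $g'+\vp*\bar j^g=Sv_g$. The identity in $\cH$ reads
\[
j^g[\sM f]+\cN^g_{f\vp}+\delta_gK_f=\rho\big[fg'+f\,\vp*\bar j^g-\vp*(f\bar j^g)\big]=\rho[\sM(v_gf)],
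\]
which is \eqref{equ:linear}. By \eqref{equ:quantitative}, $\cN^g_{f\vp}$ lies in the closure of the range of $\delta_g$. That range is orthogonal to $\rho[h]$, since $\delta_g\rho[h]=0$.

Inserting \eqref{equ:linear} into \eqref{equ:symmetry}, we get
\[
\lra{\rho[\sM(uf_1)],\rho[\sM f_2]}=\lra{\rho[\sM f_1],\rho[\sM(\bar uf_2)]}
\]
for $u=v_g$. This also holds for constant $u$. These functions span a dense subspace of $C^\infty(\T)$, so it holds for all smooth $u$. Taking $f_1=1$ and renaming $u$ gives \eqref{equ:diagonal}.
\end{proof}

\section{Identification of the Static Quantities}\label{sec:static}
In this section we show that $\bar\rho$ obeys a conservation law in which $\beta$ plays the role of time and $\mu$ that of space. We solve it from $\beta=0$ by the change of coordinates of \cite{DSY18}.

\begin{lemma}\label{lem:static}
Equation \eqref{equ:YY} has a unique continuous solution, and it is smooth. With the notation \eqref{equ:TBA},
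\begin{equation}\label{equ:static}
S=1^\dr,\quad \sM f=(1-T\vt)(Sf),\quad v_E=v,\quad \lra{\rho[h_1],\rho[h_2]}=\int_\T\overline{h_1^\dr}\,h_2^\dr\,\chi\,d\theta .
\end{equation}
\end{lemma}
\begin{proof}
Take $g=-\sin$, so that $g'=E$, and put $e=v_g$. By \eqref{equ:derivatives}, then \eqref{equ:linear} with $f=1$, and then \eqref{equ:symmetry},
\[
\pa_\beta\bar\rho(h)=-\lra{\rho[E],\rho[h]}=-\lra{j^g[1],\rho[h]}=-\lra{n_0,j^g[h]}=\pa_\mu\bar j^g(h).
\]
Thus, as distributions in $\theta$,
\begin{equation}\label{equ:law}
\pa_\beta\bar\rho=\pa_\mu(e\bar\rho).
\end{equation}
The functions $S$ and $eS=E+\vp*\bar j^g$ are $C^1$ in $(\beta,\mu)$ with values in $C^\infty(\T)$, and \eqref{equ:law} gives $\pa_\beta S=\pa_\mu(eS)$.

At $\beta=0$, the state is a product of geometric distributions in the occupation basis. By (P3), $\rho_m$ changes $\sum x_i$ by $m$, so $\om(\rho_m)=0$ for $m\ne0$. Hence $2\pi\bar\rho=(e^\mu-1)^{-1}d\theta$ and $S=\pa_\mu\log(e^\mu-1)$ at $\beta=0$. We can therefore define $\ve(\beta,\mu,\theta)$ by
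\[
\pa_\mu\ve=S,\qquad \pa_\beta\ve=eS,\qquad \ve(0,\mu,\theta)=\log(e^\mu-1).
\]

Since $S\ge1$, we have $\ve\to\infty$ as $\mu\to\infty$. Testing \eqref{equ:law} with $1$ gives $\pa_\beta\om(n_0)=\pa_\mu\om(H_0)$, and $H_0$ is bounded. So $\int_\mu^1\om(n_0)d\mu'$ differs from its value at $\beta=0$ by at most $C|\beta|$, and it diverges as $\mu\to0$. Since $S\ge(\min\vp)\,\om(n_0)$, it follows that $\ve\to-\infty$ as $\mu\to0$. Both limits are uniform in $\theta$ and locally uniform in $\beta$.

Let $\Phi\in C_c^\infty(\R\times\T)$. By \eqref{equ:law} and $\pa_\beta\ve=e\,\pa_\mu\ve$,
\[
\pa_\beta\int\Phi(\ve,\theta)\bar\rho(d\theta)=\pa_\mu\int\Phi(\ve,\theta)\,e\,\bar\rho(d\theta).
\]
Hence the image of $d\mu\,\bar\rho(d\theta)$ under the diffeomorphism $(\mu,\theta)\mapsto(\ve,\theta)$ does not depend on $\beta$. At $\beta=0$ it is $(1+e^\ve)^{-1}d\ve\,d\theta/2\pi$. We conclude that $\bar\rho=\vt S\,d\theta/2\pi$, with $\vt=(1+e^\ve)^{-1}$. This gives the first three formulas of \eqref{equ:static}, and also $eS=E^\dr$.

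The $\mu$- and $\beta$-derivatives of $\ve-\mu-\beta E+T\log(1+e^{-\ve})$ are $(1-T\vt)S-1$ and $(1-T\vt)(eS)-E$, and both vanish. The expression is zero at $\beta=0$, so $\ve$ solves \eqref{equ:YY}. The solution is unique because $T$ is an average and $u\mapsto\log(1+e^{-u})$ is a strict contraction on bounded sets.

Finally, by \eqref{equ:derivatives},
\[
\lra{n_0,\rho[\sM f]}=-\int f\,(S\pa_\mu\bar\rho-\bar\rho\,\pa_\mu S)=-\frac1{2\pi}\int fS^2\pa_\mu\vt\,d\theta=\int fS^2\chi\,d\theta .
\]
Together with \eqref{equ:diagonal} and $(\sM f)^\dr=Sf$, this proves the last formula.
\end{proof}

\section{Convergence of the Quadratic Term}\label{sec:convergence}
In this section $g=E$, and we drop it from the notation. The bound \eqref{equ:quantitative} shows that the quadratic term contributes $O(t)$. It remains to find the limit.

\subsection{Transport of Bilinear Sums}
Put $\eta[u]=\widetilde\rho[(1-T\vt)u]$, and let $\zeta[u]=\widetilde j[(1-T\vt)u]$ be its centered current. By Lemma \ref{lem:static}, $\eta$ is an isometry from $C^\infty(\T)\subset L^2(\chi\,d\theta)$ into $\cH$. By \eqref{equ:linear} and \eqref{equ:quantitative}, for every $\epsilon>0$ there are centered $K,Z\in\fS$ with
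\begin{equation}\label{equ:FD}
\zeta[u]=\eta[vu]+\delta K+Z,\qquad \|Z\|\le\epsilon .
\end{equation}

On $\mathcal K=L^2\big(\R\times\T^2,\chi(\theta)\chi(\theta')\,ds\,d\theta\,d\theta'\big)$, consider the commuting operators
\[
\cD=\big(v(\theta)-v(\theta')\big)\pa_s,\qquad \Sigma F(s,\theta,\theta')=F(-s,\theta',\theta).
\]
Let $\mathcal C$ be the span of the products $w\otimes u_1\otimes u_2$ with $w\in C_c^\infty(\R)$ and $u_1,u_2\in C^\infty(\T)$. It is a core for the skew-adjoint operator $\cD$, and $\cD\mathcal C\subset\mathcal C$. Define $\Xi_R$ on $\mathcal C$ by $\Xi_R(w\otimes u_1\otimes u_2)=\Xi_R[w,\eta[u_1],\eta[u_2]]$. Then \eqref{equ:wick} reads
\begin{equation}\label{equ:isometry}
\lim_{R\to\infty}\lra{\Xi_RF,\Xi_RF'}=\big(F,(1+\Sigma)F'\big)_{\mathcal K}.
\end{equation}

\begin{lemma}\label{lem:transport}
For $F\in\mathcal C$, we have
\begin{equation}\label{equ:transport}
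\lim_{R\to\infty}\|(U_R-1)\Xi_RF\|^2=\tfrac12\big\|(e^{\cD}-1)(1+\Sigma)F\big\|_{\mathcal K}^2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $F=w\otimes u_1\otimes u_2$. By \eqref{equ:cancel}, Taylor's formula and \eqref{equ:bilinear},
\[
R\,\delta\,\Xi_RF=\Xi_R[w',\zeta[u_1],\eta[u_2]]-\Xi_R[w',\eta[u_1],\zeta[u_2]]+O(R^{-1}).
\]
We insert \eqref{equ:FD}. The terms $\eta[vu_i]$ give $\Xi_R\cD F$. By \eqref{equ:wick}, the terms with $Z$ have norm at most $C\epsilon+o(1)$, with $C$ independent of $\epsilon$. For the terms with $\delta K$, we write
\[
\Xi_R[w',\delta K,\eta[u_2]]=\delta\,\Xi_R[w',K,\eta[u_2]]-\Xi_R[w',K,\delta\eta[u_2]],
\]
and similarly in the other slot. The last term tends to zero by \eqref{equ:wick}, since $\|\delta\eta[u_2]\|=0$. Therefore
\[
R\,\delta\,\Xi_RF=\Xi_R\cD F+\delta X_R+X_R',\qquad \sup_R\|X_R\|<\infty,\qquad \limsup_{R\to\infty}\|X_R'\|\le C\epsilon .
\]
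For $\lambda>0$, the operators $(\lambda-R\delta)^{-1}$ and $(\lambda-R\delta)^{-1}\delta$ have norms at most $1/\lambda$ and $1/R$. Letting $R\to\infty$ and then $\epsilon\to0$, we obtain for all $F\in\mathcal C$
\[
(\lambda-R\delta)^{-1}\Xi_R(\lambda-\cD)F-\Xi_RF\longrightarrow0 .
\]
The space $(\lambda-\cD)\mathcal C$ is dense in $\mathcal K$. Together with \eqref{equ:isometry}, this gives
\[
\lra{\Xi_RF,(\lambda-R\delta)^{-1}\Xi_RF}\longrightarrow\big(F,(1+\Sigma)(\lambda-\cD)^{-1}F\big)_{\mathcal K}
\]
for all $F\in\mathcal C$ and $\lambda>0$. The two sides are the Stieltjes transforms of two spectral measures: that of $-iR\delta$ in the vector $\Xi_RF$, and that of $-i\cD$ in the vector $2^{-1/2}(1+\Sigma)F$. The total masses converge by \eqref{equ:isometry}. Hence the measures converge weakly. Testing with $|e^{i\xi}-1|^2$ gives \eqref{equ:transport}.
\end{proof}

\subsection{Full Convergence to the Green--Kubo Formula}
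For a smooth kernel $\ka$, let $\ka^\dr$ be obtained by dressing both variables.

\begin{lemma}\label{lem:quadratic}
The limit of $t^{-1}\|\int_0^tU_s\cN_\ka\,ds\|^2$ as $t\to\infty$ exists and equals
\begin{equation}\label{equ:quadratic}
\frac12\iint\chi(\theta)\chi(\theta')\,|v(\theta)-v(\theta')|\,\big|\ka^\dr(\theta,\theta')-\ka^\dr(\theta',\theta)\big|^2d\theta\,d\theta' .
\end{equation}
\end{lemma}
\begin{proof}
Fix $L\ge1$ and use \eqref{equ:quantitative} with $R=Lt$. This gives
\begin{equation}\label{equ:reduce}
\Big\|t^{-1/2}\int_0^tU_s\cN_\ka\,ds-(U_t-1)\,t^{-1/2}\Pi_{Lt}\Big\|\le C_\ka L^{-1/2}.
\end{equation}
Put $W_L=W(\cdot/L)$ and $F_L=W_L\otimes\ka^\dr$. Approximate $W_L$ in $L^2$ by functions in $C_c^\infty$, and $\ka$ in $C^\infty$ by trigonometric polynomials. This yields $F\in\mathcal C$ for which $\|F-F_L\|_{\mathcal K}$ and, by \eqref{equ:bilinear}, $\limsup_t\|\Xi_tF-t^{-1/2}\Pi_{Lt}\|$ are as small as we wish. So Lemma \ref{lem:transport} gives
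\[
\lim_{t\to\infty}\|(U_t-1)\,t^{-1/2}\Pi_{Lt}\|^2=\tfrac12\big\|(e^\cD-1)(1+\Sigma)F_L\big\|_{\mathcal K}^2 .
\]
Since $W_L$ is odd almost everywhere, $(1+\Sigma)F_L=W_L(s)\big(\ka^\dr(\theta,\theta')-\ka^\dr(\theta',\theta)\big)$. The operator $e^\cD$ translates $s$ by $d=v(\theta)-v(\theta')$. The function $W_L$ has a unit jump at the origin, and elsewhere its derivative has $L^2$ norm $O(L^{-1/2})$. Hence
\[
\|W_L(\cdot+d)-W_L\|_{L^2}^2\to|d|\qquad\text{as }L\to\infty,
\]
uniformly for bounded $d$. Letting $L\to\infty$ in \eqref{equ:reduce} completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
The state is constructed in Lemma \ref{lem:cluster}, and \eqref{equ:YY} is solved in Lemma \ref{lem:static}. Let $f=\sM^{-1}h=h^\dr/1^\dr$. By \eqref{equ:linear},
\[
\int_0^tU_sj[h]\,ds=t\,\eta[vh^\dr]-\Big(\int_0^tU_s\cN_{f\vp}\,ds+(U_t-1)K_f\Big).
\]
The squared norm of the left side is the left side of \eqref{equ:main}. The vector $\eta[vh^\dr]$ is invariant under $U_t$, so by Lemma \ref{lem:linear} it is orthogonal to the bracket. Its squared norm is $\mathsf D[h]$. The term $(U_t-1)K_f$ is bounded. Hence \eqref{equ:main} holds, with $\mathsf L[h]$ given by \eqref{equ:quadratic} for $\ka=f\vp$.

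It remains to compute this kernel. The function $\ka(\theta,\theta')-\ka(\theta',\theta)$ is the integral kernel of $2\pi[f,T]$. The operator $T^\dr=(1-T\vt)^{-1}T=T(1-\vt T)^{-1}$ has kernel $\vp^\dr/2\pi$, and
\[
(1-T\vt)\,[f,T^\dr]\,(1-\vt T)=(1-T\vt)fT-Tf(1-\vt T)=[f,T].
\]
Therefore $\ka^\dr(\theta,\theta')-\ka^\dr(\theta',\theta)=(f(\theta)-f(\theta'))\vp^\dr(\theta,\theta')$, which proves \eqref{equ:onsager}.

Finally, $\chi>0$, and $\vp^\dr>0$ by the Neumann series. The function $v=S^{-1}(\sin+\vp*(v\bar\rho))$ is real analytic. It is not constant, because $\sM v=\sin$ and $\sM1=1$. So $v(\theta)\ne v(\theta')$ almost everywhere. Thus $\mathsf L[h]=0$ only if $f$ is constant, and then $h=\sM f$ is constant.
\end{proof}

\appendix
\section{Basic Properties of Hall--Littlewood Polynomials}\label{app:HL}
For $\bx\in\Z^N$ and $z_j=e^{-i\theta_j}$, put
\[
\psi_\bx(z)=\sum_{w\in S_N}w\Big(z^\bx\prod_{i<j}\frac{z_i-qz_j}{z_i-z_j}\Big),\qquad \Delta(z)=\prod_{i<j}\frac{z_i-z_j}{|z_i-qz_j|}.
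\]
We use the following facts from \cite[Chapters III and VI]{Mac95} and \cite{vDE14}. The $\psi_\bx$ with sorted index form a basis of the symmetric Laurent polynomials. This basis is triangular with respect to the monomial symmetric functions in the dominance order. It is orthogonal for the measure $|\Delta|^2d\theta/((2\pi)^NN!)$, and $\psi_\bx$ has squared norm $\prod_y[1][2]\cdots[n_y]$, where $n_y=\#\{i:x_i=y\}$. If the normalized $\psi_\bx$ is identified with the occupation vector $|(n_y)\rangle$, then $\sum_xb_{x+1}^*b_x$ becomes multiplication by $\sum_iz_i$. We define $Q[h]$ as multiplication by $\sum_ih(\theta_i)$.

Three further properties hold for arbitrary $\bx\in\Z^N$.
\begin{enumerate}
\item[(P1)] $Q_m\psi_\bx=\sum_i\psi_{\bx+me_i}$. Indeed, $\sum z_i^m$ is symmetric.
\item[(P2)] A linear relation among the $\psi$'s in $l$ variables remains true if fixed coordinates are added on both sides of all the indices. To see this, symmetrize first over the $l$ consecutive variables. The factors linking them to the other variables are symmetric in them.
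\item[(P3)] If all $x_i\in[a,b]$, then $\psi_\bx$ is a combination of sorted $\psi_{\bx'}$ with all $x_i'\in[a,b]$ and $\sum x_i'=\sum x_i$. Indeed, $\psi_\bx$ is homogeneous and its degree in each variable lies in $[a,b]$, so the claim follows from triangularity.
\end{enumerate}

\section{Araki's Estimates}\label{app:Araki}
Let $H=\sum H_x$, where $H_x$ acts on the sites $x,x+1$ and has operator norm at most $J$. We use two estimates of Araki \cite{Ara69}, see also \cite[Section 3]{BCP22}.
\begin{enumerate}
\item[(A1)] If $A$ acts on the sites $|x|\le k$, then $\delta^nA$ is a sum of at most $c_n$ nested commutators of $A$ with $n$ terms $H_x$, each supported in $|x|\le k+n$. Here $c_n$ depends only on $k$ and $n$, and $\sum_nc_nt^n/n!$ is entire.
\item[(A2)] Let the sum $H$ be finite and $|s|\le s_0$. Put $V=e^{-sH}e^{s(H-H_y)}$, and define $V^\ell$ in the same way using only the terms with $|x-y|\le\ell$. There is $G=G(Js_0)>1$ such that $V$, $V^\ell$ and their inverses have operator norm at most $G$, and $V-V^\ell$ has operator norm at most $G^\ell/\ell!$ for $\ell\ge1$.
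\end{enumerate}
Estimate (A1) is a count of commutators. Estimate (A2) follows from the same count, applied to $e^{-sH}H_ye^{sH}$, and from the equation $\pa_sV=-e^{-sH}H_ye^{sH}V$. Neither uses the dimension of the local spaces or the self-adjointness of $H_x$.

\begin{thebibliography}{99}
\bibitem{AN26a} A.~Aggarwal and M.~Nicoletti. Fluctuations for the Toda lattice. arXiv:2604.14346, 2026.
\bibitem{AN26b} A.~Aggarwal and M.~Nicoletti. Hydrodynamic limit of the Toda lattice. arXiv:2611.23805, 2026.
\bibitem{Ara69} H.~Araki. Gibbs states of a one dimensional quantum lattice. \emph{Comm. Math. Phys.}, 14:120--157, 1969.
\bibitem{BBL09} T.~Bargheer, N.~Beisert, and F.~Loebbert. Long-range deformations for integrable spin chains. \emph{J. Phys. A}, 42:285205, 2009.
\bibitem{BCDF16} B.~Bertini, M.~Collura, J.~De Nardis, and M.~Fagotti. Transport in out-of-equilibrium XXZ chains: exact profiles of charges and currents. \emph{Phys. Rev. Lett.}, 117:207201, 2016.
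\bibitem{BCP22} A.~Bluhm, \'A.~Capel, and A.~P\'erez-Hern\'andez. Exponential decay of mutual information for Gibbs states of local Hamiltonians. \emph{Quantum}, 6:650, 2022.
\bibitem{BIK98} N.~M. Bogoliubov, A.~G. Izergin, and N.~A. Kitanine. Correlation functions for a strongly correlated boson system. \emph{Nuclear Phys. B}, 516:501--528, 1998.
\bibitem{BLR00} F.~Bonetto, J.~L. Lebowitz, and L.~Rey-Bellet. Fourier's law: a challenge to theorists. In \emph{Mathematical Physics 2000}, pages 128--150. Imperial College Press, 2000.
\bibitem{BPP20} M.~Borsi, B.~Pozsgay, and L.~Pristy\'ak. Current operators in Bethe ansatz and generalized hydrodynamics: an exact quantum-classical correspondence. \emph{Phys. Rev. X}, 10:011054, 2020.
\bibitem{CDY16} O.~A. Castro-Alvaredo, B.~Doyon, and T.~Yoshimura. Emergent hydrodynamics in integrable quantum systems out of equilibrium. \emph{Phys. Rev. X}, 6:041065, 2016.
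\bibitem{CSZZ24} X.~Chen, S.~Shen, P.~Zhang, and Z.~Zhang. Global derivation of the 1D Vlasov-Poisson equation from quantum many-body dynamics with screened Coulomb potential. arXiv:2408.14767, 2024.
\bibitem{DBD18} J.~De Nardis, D.~Bernard, and B.~Doyon. Hydrodynamic diffusion in integrable systems. \emph{Phys. Rev. Lett.}, 121:160603, 2018.
\bibitem{DBD19} J.~De Nardis, D.~Bernard, and B.~Doyon. Diffusion in generalized hydrodynamics and quasiparticle scattering. \emph{SciPost Phys.}, 6:049, 2019.
\bibitem{vD06} J.~F. van Diejen. Diagonalization of an integrable discretization of the repulsive delta Bose gas on the circle. \emph{Comm. Math. Phys.}, 267:451--476, 2006.
\bibitem{vDE14} J.~F. van Diejen and E.~Emsiz. Diagonalization of the infinite $q$-boson system. \emph{J. Funct. Anal.}, 266:5801--5817, 2014.
\bibitem{Doy22} B.~Doyon. Diffusion and superdiffusion from hydrodynamic projections. \emph{J. Stat. Phys.}, 186:25, 2022.
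\bibitem{DH23} B.~Doyon and F.~H\"ubner. Towards an ab initio derivation of generalised hydrodynamics from a gas of interacting wave packets. arXiv:2307.09307.
\bibitem{DS17} B.~Doyon and H.~Spohn. Drude weight for the Lieb-Liniger Bose gas. \emph{SciPost Phys.}, 3:039, 2017.
\bibitem{DSY18} B.~Doyon, H.~Spohn, and T.~Yoshimura. A geometric viewpoint on generalized hydrodynamics. \emph{Nuclear Phys. B}, 926:570--583, 2018.
\bibitem{GHKV18} S.~Gopalakrishnan, D.~A. Huse, V.~Khemani, and R.~Vasseur. Hydrodynamics of operator spreading and quasiparticle diffusion in interacting integrable systems. \emph{Phys. Rev. B}, 98:220303, 2018.
\bibitem{KK25} Y.~Kimura and T.~Kuwahara. Clustering theorem in 1D long-range interacting systems at arbitrary temperatures. \emph{Comm. Math. Phys.}, 406, 2025.
\bibitem{LPS68} J.~L. Lebowitz, J.~K. Percus, and J.~Sykes. Time evolution of the total distribution function of a one-dimensional system of hard rods. \emph{Phys. Rev.}, 171:224--235, 1968.
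\bibitem{Mac95} I.~G. Macdonald. \emph{Symmetric Functions and Hall Polynomials}. Second edition, Oxford University Press, 1995.
\bibitem{MDY20} M.~Medenjak, J.~De Nardis, and T.~Yoshimura. Diffusion from convection. \emph{SciPost Phys.}, 9:075, 2020.
\bibitem{MKP17} M.~Medenjak, C.~Karrasch, and T.~Prosen. Lower bounding diffusion constant by the curvature of Drude weight. \emph{Phys. Rev. Lett.}, 119:080602, 2017.
\bibitem{MKlP17} M.~Medenjak, K.~Klobas, and T.~Prosen. Diffusion in deterministic interacting lattice systems. \emph{Phys. Rev. Lett.}, 119:110603, 2017.
\bibitem{Pro14} T.~Prosen. Lower bounds on high-temperature diffusion constants from quadratically extensive almost-conserved operators. \emph{Phys. Rev. E}, 89:012142, 2014.
\bibitem{Spo82} H.~Spohn. Hydrodynamical theory for equilibrium time correlation functions of hard rods. \emph{Ann. Physics}, 141:353--364, 1982.
\bibitem{Tar79} L.~Tartar. Compensated compactness and applications to partial differential equations. In \emph{Nonlinear Analysis and Mechanics: Heriot-Watt Symposium IV}, pages 136--212. Pitman, 1979.
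\bibitem{YY69} C.~N. Yang and C.~P. Yang. Thermodynamics of a one-dimensional system of bosons with repulsive delta-function interaction. \emph{J. Math. Phys.}, 10:1115--1122, 1969.
\bibitem{YS20} T.~Yoshimura and H.~Spohn. Collision rate ansatz for quantum integrable systems. \emph{SciPost Phys.}, 9:040, 2020.
\bibitem{Zam04} A.~B. Zamolodchikov. Expectation value of composite field $T\bar T$ in two-dimensional quantum field theory. arXiv:hep-th/0401146, 2004.
\bibitem{ZZM02} P.~Zhang, Y.~Zheng, and N.~J. Mauser. The limit from the Schr\"odinger-Poisson to the Vlasov-Poisson equations with general data in one dimension. \emph{Comm. Pure Appl. Math.}, 55:582--632, 2002.
\end{thebibliography}

\end{document}
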